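\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\d{\partial}
\def\cF{\mathcal{F}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\newcommand{\avs}{\overline{\mathrm{av}}\,}
\newcommand{\avi}{\underline{\mathrm{av}}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title{Convergence of noisy reaction-diffusion fronts toward the minimal travelling wave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that weak Wright-Fisher noise selects the minimal travelling wave of a monostable reaction-diffusion equation: the long-run speed and shape of the random front approach those of this wave as the population density $N$ grows. For the stochastic Fisher-KPP equation, the error on the shape has exact order $(\log N)^{-2}$. For pushed fronts it is $N^{-\beta+o(1)}$, with an explicit exponent which is smaller than $1/2$ precisely in the semi-pushed regime predicted by Birzu, Hallatschek and Korolev.
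\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $f:[0,1]\to\R_+$ be a smooth function vanishing only at $0$ and $1$, and let $\dot W$ be a space-time white noise. The frequency of an invading type in a one-dimensional population of density $N$ is modelled by
\begin{equation}
\label{eq:spde}
\d_t u=\d_x^2u+f(u)+\sqrt{\frac{u(1-u)}{N}}\;\dot W,\qquad t\geq0,\ x\in\R.
\end{equation}
The initial condition $u_0$ is continuous and $[0,1]$-valued, and equals $1$ near $-\infty$ and $0$ near $+\infty$. A solution is a continuous $[0,1]$-valued mild solution $(u_t)_{t\geq0}$, relative to some filtration $(\cF_t)_{t\geq 0}$. We refer to~\cite{Shiga} for existence and will not use uniqueness. Without noise, the equation has a travelling wave for each speed in a half-line $[c_*,+\infty)$. The wave $\phi$ with speed $c_*$ is called the \textit{minimal travelling wave}.

We study~\eqref{eq:spde} when $t\to+\infty$ first and $N\to+\infty$ afterwards. In this order of limits, every travelling wave is a priori a candidate. The \textit{weak selection principle} asserts that the speed of the random front tends to $c_*$, and the \textit{strong selection principle} that its shape tends to $\phi$ (see~\cite{BrunetDerrida,GroismanJonckheere}). We prove both for general monostable $f$, and we determine the rate at which the shape converges for the Fisher-KPP equation and for all pushed fronts. The main difficulty is that no bound on the width of the front is available uniformly in $N$, while a slowly decaying tail is enough to sustain a faster wave.

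\medskip For $f(u)=u(1-u)$, Mueller and Sowers~\cite{MuellerSowers} constructed a stationary law for the solution seen from its edge. The weak selection principle for this equation is due to Conlon and Doering~\cite{ConlonDoering}. Mueller, Mytnik and Quastel~\cite{MMQ} then proved the Brunet-Derrida correction $-\pi^2/\log^2N$ to the speed, for nonlinearities of KPP type. For general $f$, the existence of a speed is shown in~\cite{MMR}. As far as we know, the limit of the shape has not been identified for any $f$, nor the limit of the speed for general monostable $f$.

Strong selection is known for some particle systems, in particular for the Fleming-Viot system with constant drift~\cite{Tough} and for the $N$-particle branching Brownian motion~\cite{BerestyckiTough}. See also~\cite{Mercer} for weak selection in rank-based models. For pushed fronts, Birzu, Hallatschek and Korolev~\cite{BHK} predicted an intermediate, \textit{semi-pushed} regime, with fluctuations governed by anomalous powers of $N$. This has been confirmed by Tourniaire~\cite{Tourniaire} for a branching Brownian motion without interaction, designed as a model of the front. We obtain the transition for the nonlinear equation itself.

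\medskip Our starting point is the argument by which Champagnat and Villemonais~\cite{CV} show that Fleming-Viot systems select the minimal quasi-stationary distribution. They take a Lyapunov function whose decay rate exceeds the rate of rebirths. Its integral against the empirical measure then satisfies a drift inequality uniformly in $N$, which they combine with a finite time comparison with the limiting flow. The same mechanism is present in~\eqref{eq:spde}. In a frame moving at speed $c$, the weight $e^{\lambda x}$ decays at rate $c\lambda-\lambda^2$, whereas the mass ahead of the front grows at rate $f'(0)$. Unlike in~\cite{CV}, however, the growth rate may be too large inside the front, and the limiting flow need not converge exponentially fast. We proceed as follows:
\begin{itemize}
\item[-] we apply the Lyapunov argument to the excess of $u$ over a translate of $\phi$, and move this translate so as to absorb the growth inside the front; this shows that the front is not much faster than $\phi$;
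\item[-] we construct bounds on the slope which are preserved by the noisy dynamics; this shows that the front is not much steeper than $\phi$;
\item[-] since the mean speed is the mean of $\int f(u)\,dx$, a front which is neither faster nor steeper than $\phi$ has to be close to $\phi$.
\end{itemize}
The idea of playing steepness against speed is that of Berestycki and Tough~\cite{BerestyckiTough}. For deterministic equations, comparisons of steepness go back to~\cite{KPP} and were developed in~\cite{FifeMcLeod81,AHR}, and supersolutions with a moving shift come from~\cite{FifeMcLeod77,Rothe}. Our bounds on the slope are modelled on the waves with a cutoff of~\cite{BrunetDerrida,KNS}.

Section~\ref{sec:main} contains the statements, Section~\ref{sec:examples} treats two classical models, and the proofs occupy Section~\ref{sec:proofs}.

\section{Main results}
\label{sec:main}

We work under the following condition, in which $f'(0)=1$ is a normalisation.

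\medskip
\textbf{Assumption H.} The function $f$ belongs to $C^2([0,1])$, is positive on $(0,1)$, and satisfies $f(0)=f(1)=0$, $f'(0)=1$ and $f'(1)<0$.
\medskip

We recall some classical facts~\cite{AronsonWeinberger,HadelerRothe}. One has $c_*\geq2$. Let $\lambda_-\leq\lambda_+$ be the roots of $\lambda^2-c_*\lambda+1$. The wave $\phi$ decreases from $1$ to $0$ and $\phi'=-p(\phi)$, where
\begin{equation}
\label{eq:p}
p'+\frac fp=c_*\ \text{ on }(0,1),\qquad p(z)\asymp z(1-z),\qquad \lim_{z\to0}\frac{p(z)}z=\lambda_+.
\end{equation}
If $c_*=2$, the front is called \textit{pulled}, and $\phi(x)=O(xe^{-x})$ at $+\infty$. This is the case under the \textit{KPP condition} $f(z)\leq z$. If $c_*>2$, the front is called \textit{pushed}, and $\phi(x)\asymp e^{-\lambda_+x}$ at $+\infty$. We then set
\[
\beta=\min\Big\{\frac12,\ 1-\frac{\lambda_-}{\lambda_+}\Big\}.
\]

A \textit{profile} is a function $u:\R\to[0,1]$ such that $u-\mathbf 1_{\R_-}\in L^1(\R)$. Its position is $m(u)=\int(u-\mathbf 1_{\R_-})\,dx$. We normalise $\phi$ by $m(\phi)=0$, write $\phi_a=\phi(\cdot-a)$, and measure the shape by
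\[
D(u)=1\wedge\|u-\phi_{m(u)}\|_{L^1(\R)}.
\]
Let $\avs F$ and $\avi F$ be the upper and lower limits of $\frac1T\int_0^TF(t)\,dt$ as $T\to+\infty$. We are interested in
\begin{gather*}
\overline c_N=\limsup_{t\to+\infty}\frac{\E\,m(u_t)}t,\qquad
\underline c_N=\liminf_{t\to+\infty}\frac{\E\,m(u_t)}t,\\
\overline D_N=\avs\E D(u_t),\qquad \underline D_N=\avi\E D(u_t).
\end{gather*}
Finally, given an arbitrarily small $\delta>0$, we define
\[
r_N=\begin{cases}
(\log N)^{-2}&\text{under the KPP condition,}\\
(\log\log N)^2(\log N)^{-2}&\text{for other pulled fronts,}\\
N^{-\beta+\delta}&\text{for pushed fronts.}
\end{cases}
\]
In the three theorems below, $C$, $\kappa$ and $N_0$ are positive constants which depend only on $f$ and $\delta$. In particular, they do not depend on $u_0$.

\begin{thm}
\label{thm:speed}
Under Assumption~H, $\overline c_N\leq c_*+Cr_N$ for all $N\geq N_0$.
\end{thm}

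The next statement completes the weak selection principle and gives the strong one.

\begin{thm}
\label{thm:shape}
Under Assumption~H, for all $N\geq N_0$,
\[
\underline c_N\geq c_*-Cr_N\qquad\text{and}\qquad\overline D_N\leq Cr_N.
\]
\end{thm}

Our third result shows that the rate obtained for the shape is the right one.

\begin{thm}
\label{thm:lower}
Suppose that Assumption~H holds and that $N\geq N_0$.
\begin{itemize}
\item[(i)] If $f(z)=z(1-z)$, then $\underline D_N\geq\kappa(\log N)^{-2}$.
\item[(ii)] If the front is pushed, then $\underline D_N\geq N^{-\beta-\delta}$.
\end{itemize}
\end{thm}

Thus, for every pushed front, $\underline D_N$ and $\overline D_N$ are equal to $N^{-\beta+o(1)}$. The exponent is the Gaussian one when $c_*\geq3/\sqrt2$, and it is anomalous when $2<c_*<3/\sqrt2$. The latter is exactly the semi-pushed range of~\cite{BHK}.

\begin{rem}
\label{rem:stat}
Suppose that the solution seen from its front has a stationary law $\mu_N$, carried by initial conditions of the above type. Since $D$ is bounded and translation invariant, conditioning on $u_0$ and applying Fatou's lemma shows that $\int D\,d\mu_N$ obeys all the bounds stated for $\overline D_N$ and $\underline D_N$. We do not study the existence or uniqueness of $\mu_N$ for general $f$.
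\end{rem}

\begin{rem}
We do not claim that the bounds on the speed of pushed fronts are optimal. The correction predicted in~\cite{BHK} is smaller, of order $N^{-\min\{1,\lambda_+/\lambda_--1\}}$. We also do not know whether the factor $(\log\log N)^2$ is needed.
\end{rem}

\section{Examples}
\label{sec:examples}

\subsection{The stochastic Fisher-KPP equation}

Let $f(z)=z(1-z)$. For large $N$, let $\mu_N$ be the stationary law, constructed in~\cite{MuellerSowers}, of the solution seen from the right end of its support. Theorems~\ref{thm:shape} and~\ref{thm:lower} and Remark~\ref{rem:stat} give the following.

\begin{prop}
There exist $\kappa,C>0$ such that, for all large $N$,
\[
\frac{\kappa}{\log^2N}\leq\int D(u)\,\mu_N(du)\leq\frac{C}{\log^2N}.
\]
\end{prop}

The Mueller-Sowers random wave, centred at $m(u)$, therefore converges in probability in $L^1$ to the wave of speed $2$. The error has the order of the Brunet-Derrida correction, and is much larger than the amplitude $N^{-1/2}$ of the noise.

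\subsection{Cooperative growth}

Let $f(z)=z(1-z)(1+Bz)$ with $B>-1$, a model studied in~\cite{BHK}. The KPP condition holds for $B\leq1$. By~\cite{HadelerRothe}, $c_*=2$ for $B\leq2$, while $\lambda_+=\sqrt{B/2}$ and $\lambda_-=\sqrt{2/B}$ for $B>2$.

\begin{prop}
For every $B>-1$, we have $\underline c_N,\overline c_N\to c_*$ and $\overline D_N\to0$ as $N\to+\infty$. Moreover, $\underline D_N$ and $\overline D_N$ are equal to
\[
N^{-1+2/B+o(1)}\ \text{ if }2<B<4,\qquad N^{-1/2+o(1)}\ \text{ if }B\geq4.
\]
\end{prop}

The same equation describes the spread of an advantageous allele with dominance coefficient $h\in(0,1)$ in a diploid population, with $B=(1-2h)/h$. The anomalous range is then $1/6<h<1/4$.

\section{Proofs}
\label{sec:proofs}

The constants $C$ and $\kappa$ may change from line to line, and $N$ is always taken large enough. We write $\|\cdot\|_1$ for the $L^1(\R)$ norm and $\langle u,\chi\rangle=\int u\chi\,dx$. Let $P_t=e^{t\d_x^2}$, with kernel $G_t$, and let $S_t$ be the flow of the equation without noise. Set $g(z)=z(1-z)$, so that $f\asymp g$. Since $\|\phi_a-\phi_b\|_1=|a-b|$, we have $D(u)\leq2\|u-\phi_b\|_1$ for every $b$.

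The mild form of~\eqref{eq:spde} is
\begin{gather*}
u_t=P_tu_0+\int_0^tP_{t-s}f(u_s)\,ds+I_t,\\
I_t(x)=N^{-1/2}\int_0^t\!\!\int G_{t-s}(x-y)\sqrt{g(u_s(y))}\,W(ds,dy).
\end{gather*}
Taking expectations gives $P_tu_0\leq\E u_t\leq e^{Ct}P_tu_0$. Hence $u_t$ is almost surely a profile, and
\begin{equation}
\label{eq:balance}
\E\,m(u_t)=m(u_0)+\int_0^t\E\int f(u_s)\,dx\,ds.
\end{equation}
Similarly, $S_tu\asymp P_tu$ and $1-S_tu\asymp1-P_tu$ for $t\leq1$.

\subsection{Comparison with the deterministic flow}

For $t\leq1$ we set $v_t=S_tu_0$, and for $t\geq1$ we set $v_t=S_1u_{t-1}$. In both cases $\xi_t=u_t-v_t$. Given $\delta\in(0,1)$, let
\[
\eta=N^{-1+\delta},\qquad g_\eta(z)=(z+\eta)(1-z+\eta),\qquad\sigma(z)=\sqrt{\eta\,g_\eta(z)}.
\]
The next lemma uses only the mild form. It therefore also applies to $\xi_t$, $t\geq 1$, conditionally on $\cF_{t-1}$.

\begin{lem}
\label{lem:step}
Let $u_0$ be any deterministic profile. For $t\leq1$ and $k\geq1$, we have, pointwise in $x$,
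\begin{gather}
|\E\xi_t|+\E\xi_t^2\leq\frac CN\,g(v_t),\qquad\E|\xi_t|\leq Cg(v_t),\label{eq:mom}\\
\P\big(|\xi_1|>N^{-\delta/4}\sigma(v_1)\big)\leq C_kN^{-k}g(v_1).\label{eq:tail}
\end{gather}
Moreover, for every $b\in\R$,
\begin{equation}
\label{eq:L1}
\E\|\xi_1\|_1\leq CN^{-1/2}+C\|v_1-\phi_b\|_1.
\end{equation}
\end{lem}

\begin{proof}
Let $w_t=g(P_tu_0)\asymp g(v_t)$. By concavity, $P_{t-s}w_s\leq w_t$. Fix $(t,x)$ and consider the semimartingale $X_s=P_{t-s}u_s(x)$, $s\leq t$, which goes from $P_tu_0(x)$ to $u_t(x)$. Its drift lies in $[0,Cg(X_s)]$ and its martingale part ends at $I_t(x)$. Since $G_t^2\leq Ct^{-1/2}G_t$, its quadratic variation has a density at most $CN^{-1}(t-s)^{-1/2}g(X_s)$. By It\^o's formula and induction on $j\geq1$,
\begin{equation}
\label{eq:feller}
\E X_s^j\leq C_jX_0(X_0+1/N)^{j-1},
\end{equation}
and the same holds for $1-X$. With the Burkholder-Davis-Gundy inequality, we obtain
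\[
\E I_t^2\leq\frac{Cw_t}N,\qquad\big(\E I_t^{2j}\big)^{1/j}\leq\frac{C_j}{N}\Big(w_t+\frac1N\Big).
\]
Gronwall's lemma gives $|\xi_t|\leq|I_t|+C\int_0^tP_{t-s}|I_s|\,ds$. By the inequalities of Minkowski and Jensen, $\xi_t$ thus satisfies the same two bounds.

Next, $|\E f(u_s)-f(v_s)|\leq C|\E\xi_s|+C\E\xi_s^2$, so Gronwall's lemma gives $|\E\xi_t|\leq Cw_t/N$. The last part of~\eqref{eq:mom} follows from $|\xi_t|\leq\min\{u_t+v_t,\,2-u_t-v_t\}$.

If $w_1\geq N^{-2}$, then~\eqref{eq:tail} follows from the bound on $\E\xi_1^{2j}$ with $j$ large, because $N^{-\delta/2}\sigma(v_1)^2\geq\kappa N^{\delta/2}(w_1+1/N)/N$. Suppose that $w_1<N^{-2}$ and, say, $P_1u_0\leq1/2$. The event in~\eqref{eq:tail} then forces $u_1>N^{-1+3\delta/4}$. By~\eqref{eq:feller}, this has probability at most $C_jw_1N^{1-3j\delta/4}$, and we take $j$ large.

Finally, $\E|\xi_1|\leq C\min\{g(v_1),\sqrt{g(v_1)/N}\}\leq C\sqrt{g(\phi_b)/N}+C|v_1-\phi_b|$, which gives~\eqref{eq:L1}.
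\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed}}

Under the KPP condition, $\E u_t(x)\leq\min\{1,C_{u_0}e^{2t-x}\}$, so that $\overline c_N\leq2$. In the other cases, fix $c\in[c_*,c_*+1]$, $\lambda\in(0,\lambda_+)$ and $\gamma\in(0,1]$ such that
\[
c\lambda-\lambda^2\geq1+\gamma.
\]
This plays the role of the condition $\lambda_1>\|\kappa\|_\infty$ of~\cite{CV}. In Steps~1 and~2, the constants do not depend on $c$, $\lambda$ and $\gamma$. Our Lyapunov function is
\[
\cV(u,a)=\int(u-\phi_a)_+\,e^{\lambda(x-a)}\,dx.
\]

\textit{Step 1. Drift inequality without noise.} We claim that, with $K=C/\gamma$ and $C$ large enough,
\begin{equation}
\label{eq:drift}
\cV\big(S_1u,\,a+c+K\cV(u,a)\big)\leq e^{-\gamma/2}\,\cV(u,a).
\end{equation}
We may assume that $a=0$ and $s:=\cV(u,0)<\infty$. For $t\leq1$, let $a(t)=ct+Ks\sqrt t$, $\Phi=\phi_{a(t)}$ and $w=S_tu-\Phi$. Since $\Phi\geq\phi_{c_*t}=S_t\phi$,
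\begin{equation}
\label{eq:sup}
w\leq CP_t(u-\phi)_+\leq Cs\,t^{-1/2}e^{-\lambda x}.
\end{equation}
Moreover,
\[
(\d_t-\d_x^2)w\leq f(\Phi+w)-f(\Phi)-\frac{Ks}{2\sqrt t}\,p(\Phi).
\]
Choose $R$ such that $f'\leq0$ on $[\phi(-R),1]$, and consider a point where $w>0$.
\begin{itemize}
\item If $x-a(t)<-R$, the right-hand side is non-positive.
\item If $x-a(t)\geq-R$ and $\Phi\geq\kappa\gamma$, then $p(\Phi)\geq\kappa'\gamma$ for some $\kappa'>0$, and $w\leq Cst^{-1/2}$ by~\eqref{eq:sup}. By the choice of $K$, the right-hand side is again non-positive.
\item If $x-a(t)\geq-R$ and $\Phi<\kappa\gamma$, the right-hand side is at most $(1+C\Phi+Cw)w\leq(1+\gamma/2+Cst^{-1/2})w$, provided that $\kappa$ is small.
\end{itemize}
The comparison principle yields $w(1,\cdot)\leq e^{1+\gamma/2+Cs}P_1(u-\phi)_+$. The left-hand side of~\eqref{eq:drift} is therefore at most $s\exp(1+\gamma/2+Cs+\lambda^2-\lambda c-\lambda Ks)$. Since $\lambda\geq1/(c_*+1)$, the claim follows.

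\medskip\textit{Step 2. Effect of the noise.} Fix $\alpha\in(0,1/2]$. In the setting of Lemma~\ref{lem:step}, we have, for every $b\in(0,1)$,
\begin{equation}
\label{eq:pos}
\E(u_1-b)_+\leq(v_1-b)_++\frac{Cv_1}N+Cb^{1-\alpha}N^{-\alpha}.
\end{equation}
Indeed, $(u_1-b)_+=u_1-b+(b-u_1)_+$ and $\E u_1\leq v_1+Cv_1/N$, so it suffices to bound $\E(b-u_1)_+-(b-v_1)_+$. This difference is always at most $b$. If $v_1\leq2b$, it is at most $\E|\xi_1|\leq C\sqrt{b/N}$. If $v_1>2b$, it is at most $b\,\P(|\xi_1|>v_1/2)\leq C/N$. In all cases it is at most $C\min\{b,\sqrt{b/N}\}\leq Cb^{1-\alpha}N^{-\alpha}$.

Define $a_0=0$, $s_n=\cV(u_n,a_n)$ and $a_{n+1}=a_n+c+Ks_n$, and let $J=\int\phi^{1-\alpha}e^{\lambda x}dx$. Note that $s_0<\infty$ and that $a_{n+1}$ is $\cF_n$-measurable. We apply~\eqref{eq:pos} with $b=\phi_{a_{n+1}}(x)$, integrate, and use~\eqref{eq:drift}:
\[
\E(s_{n+1}\mid\cF_n)\leq(1+C/N)\,e^{-\gamma/2}s_n+CJN^{-\alpha}.
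\]
If $\gamma N$ is large, this gives $\limsup_n\E s_n\leq CJN^{-\alpha}/\gamma$. Now $m(u_n)\leq a_n+s_n+C$, and $\E\,m(u_t)$ is non-decreasing by~\eqref{eq:balance}. Hence
\[
\overline c_N\leq c+CJ\gamma^{-2}N^{-\alpha}.
\]

\textit{Step 3. Choice of the parameters.} For a pushed front, take $c=c_*$, $\lambda$ slightly larger than $\lambda_-$, and $\alpha$ slightly smaller than $\beta$, with $\lambda<(1-\alpha)\lambda_+$. Then $\gamma$ can be chosen positive and $J<\infty$.

For a pulled front, let $\zeta=16\log\log N/\log N$, and take $\lambda=1-\zeta$, $c=2+3\zeta^2$, $\gamma=\zeta^2$ and $\alpha=\zeta/2$. Then $J\leq C\zeta^{-2}$, and $\overline c_N\leq2+3\zeta^2+C\zeta^{-6}(\log N)^{-8}\leq2+C\zeta^2$. Theorem~\ref{thm:speed} is proved.

\subsection{Proof of Theorem~\ref{thm:shape}}
\label{sec:shape}

Let $K$ be a large constant. For a pulled front, take $\delta=1/2$ in the definition of $\eta$, and $\eps=K(\log N)^{-2}$. For a pushed front, take $\delta$ small, $\nu=1-\beta+\delta$ and $\eps=K\eta^{1-\nu}$. In both cases $N^{-1/2}\leq\sqrt\eta\leq\eps$. Since $\delta$ is arbitrary in the pushed case, it is enough to prove the theorem with $r_N+\eps$ in place of $r_N$.

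\medskip\textit{Step 1. Construction of barriers.} Let
\[
\rho(z)=\sqrt{\frac\eta{z+\eta}}-\sqrt{\frac\eta{1-z+\eta}}.
\]
Then $|\rho|\leq1$, $\int_0^1\rho=0$ and $\rho'\leq-\kappa\sigma/g_\eta^2$. For $\theta\geq\eta$, let $q_\theta$ solve
\begin{equation}
\label{eq:q}
q_\theta'+\frac f{q_\theta}=c_*-\eps+\rho,\qquad q_\theta(1)=\theta.
\end{equation}
Since $f>0$ on $(0,1)$, the solution exists and is positive on $(0,1]$. We have $q_\theta'\leq c_*+1$. If $\theta'\leq\theta$, the difference $q_\theta-q_{\theta'}$ is non-negative and non-decreasing, so
\begin{equation}
\label{eq:mono}
0\leq q_\theta-q_{\theta'}\leq\theta-\theta'.
\end{equation}
Write $q=q_\eta$. We claim that, for all $\theta\geq\eta$,
\begin{equation}
\label{eq:qbounds}
q\geq p,\qquad q_\theta\geq\kappa g_\eta,\qquad|q_\theta'|\leq C.
\end{equation}
The function $h=q-p$ satisfies $h(1)>0$ and
\begin{equation}
\label{eq:h}
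h'=\rho-\eps+\frac f{pq}\,h.
\end{equation}
Hence $h>0$ on any interval $[z,1]$ on which $\rho<\eps$. Let $K_1=2c_*+2$. We first find $z_1\geq\eta$ such that $h\geq0$ on $[z_1,1]$ and $q(z_1)\geq K_1z_1$.

In the pulled case, $\rho\leq\eps/2$ on $[\eta^{1/2},1]$, so $h\geq0$ there. Consider $y=q(z)/z$ as a function of $s=\log(1/z)$. For $z\in[\eta^{1/2},\eta^{1/4}]$, we have $y\geq\kappa$ and $f(z)/z\geq1-Cz$, whence
\[
\frac{dy}{ds}=y-2+\eps-\rho+\frac{f(z)}{zy}\geq\frac{(y-1)^2}y+\frac\eps4.
\]
Thus $y$ cannot stay below $K_1$ on an $s$-interval longer than $2\pi\sqrt{K_1/\eps}$. The available interval has length $\frac18\log N$, so $z_1$ exists if $K$ is large.

In the pushed case, $zf(z)/p(z)^2\to\lambda_+^{-2}=\lambda_-/\lambda_+$ as $z\to0$. We can thus fix $\nu'<\nu$ and $z_0\leq1/4$ such that $f/p^2\leq\nu'/z$ on $(0,z_0]$. On $[z_0,1]$ we have $\rho\leq\eps/2$, and so $h\geq0$. On $[z_0,2z_0]$ we have $h'\leq-\eps/2+Ch$. Hence $h(z_0)\geq\kappa_1\eps$, with $\kappa_1>0$ independent of $K$. Let $\ell(z)=\kappa_1\eps z^\nu$. At any point of $[\eta,z_0]$ where $h=\ell$,
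\[
(h-\ell)'\leq\sqrt{\eta/z}-(\nu-\nu')\kappa_1K\eta^{1-\nu}z^{\nu-1}<0
\]
if $K$ is large, because $\nu>1/2$. Therefore $h\geq\ell$ on $[\eta,z_0]$. In particular $q(\eta)\geq\kappa_1K\eta$, and we can take $z_1=\eta$.

In both cases, for $z\leq z_1$, we get $q(z)\geq q(z_1)-(c_*+1)z_1\geq p(z)+\eta$, since $p(z)\leq c_*z$. Also $q(z)\geq\eta-(c_*+1)(1-z)$. Together with $p\asymp g$, \eqref{eq:mono} and~\eqref{eq:q}, this proves~\eqref{eq:qbounds}. In particular, $q_\theta\in C^2([0,1])$. Integrating~\eqref{eq:p} and~\eqref{eq:q}, we also find
\begin{equation}
\label{eq:Delta}
0\leq\Delta:=\int_0^1f\Big(\frac1p-\frac1q\Big)=c_*-\int_0^1\frac fq\leq\eps+\eta\leq2\eps.
\end{equation}

\textit{Step 2. The deterministic flow improves the barriers.} We show that there is $\kappa_0>0$ such that, for all $\theta\geq\eta$ and all $C^1$ profiles $v$,
\begin{equation}
\label{eq:improve}
|\d_xv|\leq q_\theta(v)\quad\Longrightarrow\quad|\d_xS_1v|\leq(q_\theta-\kappa_0\sigma)(S_1v).
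\end{equation}
For $t\leq1$, let $Q=q_\theta-\kappa_0t\sigma$. We have $\eta\leq\sigma\leq g_\eta$, $|\sigma'|\leq C\sigma/g_\eta$ and $|\sigma''|\leq C\sigma/g_\eta^2$. For small $\kappa_0$, it follows that $Q\geq\kappa g_\eta$ and $|Q'|\leq C$. Using $f\leq Cg_\eta$, we obtain
\[
\Big(Q'+\frac fQ\Big)'=\rho'-\kappa_0t\sigma''+\kappa_0t\Big(\frac{f\sigma}{q_\theta Q}\Big)'\leq(-\kappa+C\kappa_0)\frac\sigma{g_\eta^2}.
\]
Hence $Q^2(Q'+f/Q)'\leq-\kappa_0\sigma$ if $\kappa_0$ is small enough. Now let $H=\pm\d_xS_tv-Q(S_tv)$. With all functions of $z$ evaluated at $S_tv$, a direct computation gives
\[
(\d_t-\d_x^2)H=\big[f'+Q''(H+2Q)\big]H+Q^2\Big(Q'+\frac fQ\Big)'+\kappa_0\sigma.
\]
The function $H$ and the coefficient in square brackets are bounded, and the last two terms have a non-positive sum. The maximum principle gives $H\leq0$, which proves~\eqref{eq:improve}.

\medskip\textit{Step 3. The noise does not destroy the barriers.} For $t\geq1$, let $B_t$ be the event that $|\xi_t|\leq N^{-\delta/4}\sigma(v_t)$ outside a set of Lebesgue measure at most $N^{-3}$. By~\eqref{eq:mom} and $f\asymp g$,
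\begin{equation}
\label{eq:ff}
\Big|\E\int f(u_t)\,dx-\E\int f(v_t)\,dx\Big|\leq\frac CN\,\E\int f(v_t)\,dx.
\end{equation}
Integrating~\eqref{eq:tail} in $x$ thus gives $\P(B_t^c)\leq C_kN^{-k}\E\int f(u_t)\,dx$ for every $k$. By~\eqref{eq:balance} and Theorem~\ref{thm:speed},
\begin{equation}
\label{eq:bad}
\avs\P(B_t^c)\leq C_kN^{-k}.
\end{equation}

On $B_t$, the concavity of $g_\eta$ yields
\[
P_1(\xi_t^2)\leq N^{-\delta/2}\eta\,g_\eta(P_1v_t)+N^{-3}\leq CN^{-\delta/2}\sigma(S_1v_t)^2.
\]
The difference $Y_s=S_su_t-S_sv_t$ satisfies $Y_s^2\leq CP_s(\xi_t^2)$ for $s\leq1$. By the Cauchy-Schwarz inequality, $|\d_xP_sF|\leq Cs^{-1/2}(P_sF^2)^{1/2}$ for bounded $F$. Duhamel's formula then gives
\[
|Y_1|+|\d_xY_1|\leq C\big(P_1(\xi_t^2)\big)^{1/2}\leq CN^{-\delta/4}\sigma(S_1v_t).
\]
Recall that $v_{t+1}=S_1u_t$. If $B_t$ occurs and $|\d_xv_t|\leq q_\theta(v_t)$, then~\eqref{eq:improve}, \eqref{eq:qbounds} and~\eqref{eq:mono} show that
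\[
|\d_xv_{t+1}|\leq q_\theta(v_{t+1})-\frac{\kappa_0\eta}2\leq q_{\theta'}(v_{t+1}),\qquad\theta'=\max\Big\{\eta,\ \theta-\frac{\kappa_0\eta}2\Big\}.
\]
For $t\geq 1$ we always have $|\d_xv_t|\leq C\leq q_{\theta_0}(v_t)$, for a constant $\theta_0$, because $q_\theta\geq\theta-c_*-1$. Let $n_0=\lceil2\theta_0/(\kappa_0\eta)\rceil\leq CN$ and, for $t\geq n_0+1$, let $\Omega_t=B_{t-1}\cap\dots\cap B_{t-n_0}$. Iterating the last display and using~\eqref{eq:bad}, we conclude that
\begin{equation}
\label{eq:steep}
|\d_xv_t|\leq q(v_t)\ \text{ on }\Omega_t,\qquad\avs\P(\Omega_t^c)\leq C/N.
\end{equation}

\textit{Step 4. Rigidity.} Let $v$ be a $C^1$ profile with $|\d_xv|\leq q(v)$. We show that
\begin{equation}
\label{eq:rigid}
\int f(v)\,dx\geq c_*-2\eps,\qquad D(v)\leq C\Big(\int f(v)\,dx-c_*+4\eps\Big).
\end{equation}
Let $\omega$ solve $\omega'=-q(\omega)$ with $\omega(0)=1/2$, extended by $0$ and $1$ once it reaches these values, and let $\omega_a=\omega(\cdot-a)$. For any continuous $F\geq0$ vanishing at $0$ and $1$,
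\[
\int F(v)\,dx\geq\int\frac{F(v)}{q(v)}\,|\d_xv|\,dx\geq\int_0^1\frac Fq=\int F(\omega)\,dx.
\]
With $F=f$ and~\eqref{eq:Delta}, this gives the first inequality. Let $g_0(z)=\min\{z,1-z\}$ and choose $\kappa$ such that $f\geq\kappa g_0$. With $F=f-\kappa g_0$, we get
\[
X:=\int f(v)\,dx-c_*+\Delta\geq\kappa\int\big(g_0(v)-g_0(\omega)\big)\,dx.
\]
Let $a\leq b$ be the first and last points where $v=1/2$. The bound on the slope gives $1/2\leq v\leq\omega_a$ on $(-\infty,a]$ and $\omega_b\leq v\leq1/2$ on $[b,+\infty)$. The last integral is therefore equal to
\[
\int_{-\infty}^a|v-\omega_a|\,dx+\int_a^bg_0(v)\,dx+\int_b^{+\infty}|v-\omega_b|\,dx.
\]
Since $|\d_xv|\leq C$, the middle term is at least $\kappa\min\{1,b-a\}$. Since $\|\omega_a-\omega_b\|_1=b-a$, we deduce that $1\wedge\|v-\omega_a\|_1\leq CX$. Finally, comparing inverse functions, the $L^1$ distance between $\omega$ and the translate of $\phi$ equal to $1/2$ at $0$ is
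\[
\int_0^1g_0\Big(\frac1p-\frac1q\Big)\leq C\Delta.
\]
Thus $D(v)\leq C(X+\Delta)$, which proves~\eqref{eq:rigid}.

\medskip\textit{Step 5. Conclusion.} By~\eqref{eq:steep} and~\eqref{eq:rigid},
\begin{gather*}
\E\int f(v_t)\,dx\geq(c_*-2\eps)\,\P(\Omega_t),\\
\E D(v_t)\leq C\Big(\E\int f(v_t)\,dx-c_*+4\eps\Big)+C\,\P(\Omega_t^c).
\end{gather*}
We average in time and use~\eqref{eq:balance}, \eqref{eq:ff} and Theorem~\ref{thm:speed}. This gives $\underline c_N\geq c_*-C\eps$ and $\avs\E D(v_t)\leq C(r_N+\eps)$. By~\eqref{eq:L1}, $\E D(u_t)\leq C\,\E D(v_t)+CN^{-1/2}$. Theorem~\ref{thm:shape} is proved.

\subsection{Proof of Theorem~\ref{thm:lower}}

We begin with~(i). Let $R_t=\sup\{x:u_t(x)>0\}$. The theorem of Mueller, Mytnik and Quastel~\cite{MMQ} states that the almost sure limit of $R_t/t$ equals
\[
2-\frac{\pi^2}{\log^2N}+O\Big(\frac{\log\log N}{\log^3N}\Big).
\]
Let $F_t=\int_0^t\int f(u_s)\,dx\,ds$. The process $m(u_t)-F_t$ is a continuous martingale with quadratic variation $F_t/N$, so it is almost surely $o(F_t)+O(1)$. Since $m(u_t)\leq R_t$, we get $\limsup F_t/t\leq2-(\log N)^{-2}$ almost surely. On the other hand, $\int f(\phi)\,dx=2$ and $f$ is Lipschitz and non-negative, so $2-\int f(u)\,dx\leq CD(u)$ for every profile $u$. Fatou's lemma gives~(i).

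\medskip We turn to~(ii). From now on we work in the frame moving at speed $c_*$, and keep the same notation. The equation gains a term $c_*\d_xu$, the wave $\phi$ is a fixed point of $S_t$, and Lemma~\ref{lem:step} is unchanged.

\medskip\textit{Step 1. Fluctuations in unit time.} Let $u_0$ be a deterministic profile and $\chi$ a bounded function. Let $(\tilde\chi_s)_{s\leq1}$ solve
\[
-\d_s\tilde\chi=\d_x^2\tilde\chi-c_*\d_x\tilde\chi+f'(v_s)\tilde\chi,\qquad\tilde\chi_1=\chi.
\]
Testing the equation of $\xi$ against $\tilde\chi$ and using~\eqref{eq:mom}, we get
\begin{equation}
\label{eq:rep}
\langle\xi_1,\chi\rangle=\cN_1+\mathcal R,\qquad\E|\mathcal R|\leq\frac CN\,\langle g(v_1),|\chi|\rangle,
\end{equation}
where $\cN$ is a continuous square integrable martingale starting from $0$, with quadratic variation $[\cN]_1=N^{-1}\int_0^1\langle g(u_s),\tilde\chi_s^2\rangle\,ds$.

Suppose that $g(v_s)\geq y$ and $|\tilde\chi_s|\geq L$ on a space-time rectangle of fixed size, where $Ny\to+\infty$. We claim that
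\begin{equation}
\label{eq:anti}
\E|b+\cN_1|\geq\kappa L\sqrt{y/N}\qquad\text{for every }b\in\R.
\end{equation}
By~\eqref{eq:mom}, $\E|g(u_s)/g(v_s)-1|\leq C(Ny)^{-1/2}$ on the rectangle. Hence $[\cN]_1\geq\varsigma^2:=\kappa L^2y/N$ with probability at least $3/4$. Let $\tau$ be the first time at which $|\cN|=\varsigma/2$. Since $\E[\cN]_{\tau\wedge1}\leq\varsigma^2/4$, we have $\P(\tau\leq1)\geq1/2$, and so $\E|\cN_1|\geq\E|\cN_{\tau\wedge1}|\geq\varsigma/4$. As $\cN_1$ is centred, $\E|b+\cN_1|\geq\frac12\E|\cN_1|$, which proves~\eqref{eq:anti}.

\medskip\textit{Step 2. The case $\beta=1/2$.} Fix a non-zero $\chi\in C_c^\infty(\R)$ with $\langle\phi',\chi\rangle=0$. Suppose that $m(u_0)=0$ and $D(u_0)\leq N^{-1/3}$. Then~\eqref{eq:anti} applies with constant $y$ and $L$, on a rectangle close to $s=1$. With~\eqref{eq:rep}, it gives $\E|\langle u_1-\phi,\chi\rangle|\geq\kappa N^{-1/2}$. By the choice of $\chi$,
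\[
|\langle u_1-\phi,\chi\rangle|\leq CD(u_1)+C\big(1\wedge m(u_1)^2\big).
\]
Now $m(u_1)=\langle\xi_1,1\rangle+O(N^{-1/3})$, so~\eqref{eq:rep}, applied to the constant function $1$, gives $\E(1\wedge m(u_1)^2)\leq CN^{-2/3}$. Hence $\E D(u_1)\geq\kappa N^{-1/2}$. By Theorem~\ref{thm:shape}, $\avi\P(D(u_t)\leq N^{-1/3})\geq1/2$. Conditioning on $\cF_t$ and translating, we obtain $\underline D_N\geq\kappa N^{-1/2}$.

\medskip In the remaining steps $\beta<1/2$. We show that the fluctuations created near the point where $\phi\approx1/N$ are transported to the middle of the front.

\medskip\textit{Step 3. Linearisation.} Let $\mathcal L=\d_x^2+c_*\d_x+f'(\phi)$, let $\Pi=e^{\mathcal L}$, and let $\Pi^*$ be its adjoint. The function $\psi=|\phi'|e^{c_*x}$ satisfies $\mathcal L^*\psi=0$, and $\psi\asymp e^{\lambda_-x}$ at $+\infty$. If $\|u-\phi\|_1\leq1$, then $\|S_su-\phi\|_\infty\leq Cs^{-1/2}\|u-\phi\|_1$ for $s\leq1$, and the Feynman-Kac formula gives
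\begin{equation}
\label{eq:lin}
|S_1u-\phi-\Pi(u-\phi)|\leq C\|u-\phi\|_1\,\Pi|u-\phi|.
\end{equation}
Since $\lambda_+/\lambda_-=1/(1-\beta)\in(1+\beta,2)$, we can fix
\[
r\in(1+\beta,\lambda_+/\lambda_-),\qquad\lambda\in(r\lambda_-,\lambda_+),\qquad V(x)=e^{\lambda x}.
\]
Then $\psi\leq CV$, and $\psi/V\to0$ at $+\infty$. As $c_*\lambda-\lambda^2>1$ and $\limsup_{|x|\to\infty}f'(\phi)=1$, there is $\gamma>0$ such that $\mathcal L^*V\leq-\gamma V+C\psi$. Therefore
\begin{equation}
\label{eq:PiV}
(\Pi^*)^nV\leq e^{-\gamma n}V+C\psi,\qquad n\geq0.
\end{equation}
We combine~\eqref{eq:lin} and~\eqref{eq:PiV} with the bound $\psi\leq\zeta V+C_\zeta$, for a small $\zeta>0$, and with $\E u_1\leq(1+C/N)v_1$. This gives $\eps_0>0$ such that, if $\|u_0-\phi\|_1\leq\eps_0$,
\begin{equation}
\label{eq:lyap}
\max\big\{\langle v_1,V\rangle,\ \E\langle u_1,V\rangle\big\}\leq e^{-\gamma/2}\langle u_0,V\rangle+C.
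\end{equation}

Let $T=\lceil K_2\log N\rceil$, with $K_2$ a large constant. Set $\chi_T=\psi\mathbf 1_{(-\infty,R]}$ and $\chi_n=(\Pi^*)^{T-n}\chi_T$. We have $\psi-\chi_T\leq\zeta V$, with $\zeta$ as small as we like if $R$ is a large constant. By~\eqref{eq:PiV}, we can thus choose $R$ and $K_2$ such that
\begin{equation}
\label{eq:chi}
0\leq\chi_n\leq\psi\ \text{ for all }n\leq T,\qquad\chi_1\geq\psi/2\ \text{ on }[0,\log N].
\end{equation}

\textit{Step 4. Good starting times.} We use the notation of Section~\ref{sec:shape}, and the constants in $O(\delta)$ depend only on $f$. We show that there are a constant $C_1$ and a point $x_N=(1-O(\delta))\lambda_+^{-1}\log N\leq\lambda_+^{-1}\log N$ such that the event $A_t$ defined by
\begin{equation}
\label{eq:A}
D(u_t)\leq\frac1T,\qquad\langle u_t,V\rangle\leq C_1e^{\lambda m(u_t)},\qquad\int_{x_N}^{x_N+1}u_t\big(m(u_t)+x\big)\,dx\geq\eta
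\end{equation}
satisfies $\avi\P(A_t)\geq\kappa$.

By Theorem~\ref{thm:shape}, the first condition fails with a time-averaged probability which tends to $0$ as $N\to+\infty$.

For the second one, let $Z_t=\langle u_t,V\rangle$. We always have $\E(Z_{t+1}\mid\cF_t)\leq CZ_t$. By~\eqref{eq:lyap} and translation invariance, $\E(Z_{t+1}\mid\cF_t)\leq e^{-\gamma/4}Z_t$ whenever $D(u_t)\leq\eps_0$ and $Z_t>C_1e^{\lambda m(u_t)}$, if $C_1$ is large. Jensen's inequality gives
\[
\E\log Z_{t+1}-\E\log Z_t\leq-\frac\gamma4+C\,\P\big(D(u_t)>\eps_0\text{ or }Z_t\leq C_1e^{\lambda m(u_t)}\big).
\]
Among profiles with a given position, the step function minimises $\langle u,V\rangle$, so $\log Z_t\geq\lambda m(u_t)-\log\lambda$. In the moving frame, $\liminf\E\,m(u_t)/t\geq-Cr_N$. Averaging in time, we see that the second condition holds with a time-averaged probability bounded from below.

For the third one, we bound $q$ from above. By~\eqref{eq:h} and $h\geq0$, we have $h\leq\eta+\eps+\int_0^1|\rho|\leq C\eps$. Fix $z_2\leq1/2$ such that $p(z)\leq(\lambda_++\delta)z$ and $f(z)\geq(1-\delta)z$ on $[0,z_2]$. Let $z$ decrease from $z_2$. As long as $h(z)\leq\delta z$, we have
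\[
\frac f{pq}\geq\frac{\nu_1}z,\qquad\nu_1=\frac{1-\delta}{(\lambda_++2\delta)^2}=1-\beta-O(\delta).
\]
Since $\rho\geq0$ there, $(z^{-\nu_1}h)'\geq-\eps z^{-\nu_1}$, and so $h(z)\leq C\eps z^{\nu_1}$. The condition $h(z)\leq\delta z$ therefore persists down to $z=N^{-1+O(\delta)}$, and $q(z)\leq(\lambda_++2\delta)z$ in this range. We can thus choose $x_N$ as announced so that, for any fixed $b$, $\omega(x_N+b)\geq4\eta$ when $N$ is large.

On $\Omega_t\cap B_t\cap\{D(u_t)\leq1/T\}$, there is a point at bounded distance from $m(u_t)$ where $v_t\geq1/2$. By~\eqref{eq:steep}, $v_t\geq4\eta$ on $m(u_t)+[x_N,x_N+1]$. On this interval, $u_t\geq v_t/2$ outside a set of measure $N^{-3}$. So the third condition holds, and $\avi\P(A_t)\geq\kappa$.

\medskip\textit{Step 5. Transport of the fluctuations.} Let
\[
\Lambda_t=1\wedge\max_{0\leq n\leq T}\|u_{t+n}-\phi_{m(u_t)}\|_1.
\]
We show that
\begin{equation}
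\label{eq:Lambda}
\E(\Lambda_t\mid\cF_t)\geq N^{-\beta-O(\delta)}\quad\text{on }A_t.
\end{equation}
We may assume that $t=0$, that $u_0$ is deterministic and satisfies~\eqref{eq:A}, and that $m(u_0)=0$. Write $\Lambda=\Lambda_0$ and $w_n=u_n-\phi$. Let $\tau\geq1$ be the minimum of $T$ and of the first integer $n$ such that $\|w_n\|_1>1/T$, and set
\[
U=\sum_{n<\tau}\langle|\xi_{n+1}|,\psi\rangle.
\]
By~\eqref{eq:lyap}, $\E(\langle v_{n+1},V\rangle;\,n<\tau)\leq C$ for all $n$. Interpolating between the first and second moments in~\eqref{eq:mom} gives $\E(|\xi_{n+1}|^r\mid\cF_n)\leq CN^{1-r}v_{n+1}$. Since $r\lambda_-<\lambda<c_*$, H\"older's inequality gives $\langle|\xi|,\psi\rangle^r\leq C\langle|\xi|^r,V\rangle$. Hence
\begin{equation}
\label{eq:U}
\E U^r\leq CT^rN^{1-r}.
\end{equation}

By~\eqref{eq:lin} and $\Pi^*\psi=\psi$, we have, for $n<\tau$,
\[
\langle|w_{n+1}|,\psi\rangle\leq(1+C/T)\langle|w_n|,\psi\rangle+\langle|\xi_{n+1}|,\psi\rangle.
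\]
Thus $\langle|w_n|,\psi\rangle\leq C(1+U)$ for $n\leq\tau$. Let $X_n=\langle w_n,\chi_n\rangle$. Again by~\eqref{eq:lin}, for $n<\tau$,
\[
\big|X_{n+1}-X_n-\langle\xi_{n+1},\chi_{n+1}\rangle\big|\leq C\|w_n\|_1\langle|w_n|,\psi\rangle\leq C\Lambda(1+U).
\]
If $\tau=T$, then $|X_\tau|\leq C\Lambda$, because $\chi_T$ is bounded and integrable. If $\tau<T$, then $\Lambda\geq1/T$, and so $|X_\tau|\leq CT\Lambda(1+U)$. Since $\Lambda U\leq\Lambda+U^r$, we obtain in both cases
\[
\Big|X_0+\sum_{n<\tau}\langle\xi_{n+1},\chi_{n+1}\rangle\Big|\leq CT(\Lambda+U^r).
\]
We condition the sum on $\cF_1$. By~\eqref{eq:mom}, the conditional expectation of each term with $n\geq1$ has mean absolute value at most $C/N$. With~\eqref{eq:U}, this gives
\[
\E\big|X_0+\langle\xi_1,\chi_1\rangle\big|\leq CT\,\E\Lambda+CT^{r+1}N^{1-r}.
\]
Now apply Step~1 with $\chi=\chi_1$, on the rectangle $[1/2,1]\times[x_N,x_N+1]$. By~\eqref{eq:A} we can take $y=\kappa\eta$, and by~\eqref{eq:chi} we can take $L=\kappa e^{\lambda_-x_N}$. The left-hand side is therefore at least
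\[
\kappa e^{\lambda_-x_N}\sqrt{\eta/N}-C/N\geq N^{-\beta-O(\delta)}.
\]
Since $r-1>\beta$, \eqref{eq:Lambda} follows for small $\delta$.

\medskip\textit{Step 6. Conclusion.} If $D(u_s)<1$, then $\|v_{s+1}-\phi_{m(u_s)}\|_1\leq CD(u_s)$. By~\eqref{eq:L1}, we deduce that
\[
\E\big(1\wedge|m(u_{s+1})-m(u_s)|\big)\leq C\,\E D(u_s)+CN^{-1/2}.
\]
The triangle inequality then gives $\E\Lambda_t\leq C\sum_{n=0}^T\E D(u_{t+n})+CTN^{-1/2}$. Averaging in time and using Steps~4 and~5, we find
\[
\kappa N^{-\beta-O(\delta)}\leq CT\big(\underline D_N+N^{-1/2}\big).
\]
Since $\beta<1/2$, $T=O(\log N)$ and $\delta$ is arbitrarily small, Theorem~\ref{thm:lower} is proved.

\end{document}
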